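\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\spa}{\mathfrak{sp}}
\newcommand{\ai}{\mathfrak{a}}
\newcommand{\bi}{\mathfrak{b}}
\newcommand{\Sr}{{\rm S}}
\newcommand{\Ur}{{\rm U}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\la}{\lambda}
\newcommand{\De}{\Delta}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\diag}{diag}
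\DeclareMathOperator{\dv}{div}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mthm}{Main Theorem}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\begin{document}

\title{\Large\bf Symmetric invariants of centralizers\\ in types $B$ and $D$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Premet conjectured that the symmetric invariants of the centralizer of a
nilpotent element in a simple Lie algebra form a polynomial algebra. This
holds in types $A$ and $C$, and counterexamples are known in types $E_8$ and
$D_7$. We determine the algebra of invariants for every nilpotent element in
types $B$ and $D$. We show that it is always finitely generated, and we find
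all Jordan types for which it is polynomial. This completes the solution of
Premet's problem for the classical Lie algebras. The proof starts from the
relations which the Jordan form of a matrix imposes on its shifted
characteristic polynomial.
\end{abstract}

\section{Introduction}
\label{sec:int}

\paragraph{Symmetric invariants of centralizers.}

Let $\g$ be a complex reductive Lie algebra of rank $n$, and let $\g^e$ be the
centralizer of a nilpotent element $e\in\g$. We study the algebra of
invariants
\[
\Zc_e=\Sr(\g^e)^{\g^e}.
\]
By Duflo's theorem \cite{d}, it is isomorphic to the center of $\Ur(\g^e)$.
Its transcendence degree is at most the index of $\g^e$, and
\begin{equation}\label{index}
\ind\g^e=n.
\end{equation}
This equality, conjectured by Bolsinov and Elashvili, was proved for the
classical Lie algebras by Yakimova \cite{y:ic}.

An invariant form on $\g$ identifies $\Sr(\g^e)$ with the algebra of
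polynomial functions on $\g/[\g,e]$. If $P$ is an invariant polynomial on
$\g$, then the lowest nonzero coefficient of $P(e+tx)$ as a polynomial in $t$
is an element of $\Zc_e$; see \cite{ppy} and \cite{my}. It is called the
{\em initial term} of $P$.

\paragraph{Premet's problem.}

The algebra $\Zc_0$ is polynomial by Chevalley's theorem, and Premet
conjectured that the same is true for every $e$. Panyushev, Premet and
Yakimova \cite{ppy} proved the conjecture under two assumptions: the initial
terms of some basic invariants are algebraically independent, and the singular
set of $(\g^e)^*$ has codimension at least two. They verified both for all $e$
in types $A$ and $C$, and observed that each can fail in the orthogonal
case. Another proof in type $A$ is due to Brown and Brundan \cite{bb}. The
same two assumptions underlie the quantization of the shift of argument
subalgebras of $\Sr(\g^e)$ by Arakawa and Premet \cite{ap}.

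Yakimova \cite{y:ce} disproved the conjecture for the minimal orbit in type
$E_8$. The problem is therefore to describe $\Zc_e$ and to decide for which
$e$ it is polynomial. The strongest results in this direction are those of
Charbonnel and Moreau \cite{cm1,cm2}. They call $e$ {\em good} if some $n$
homogeneous elements of $\Zc_e$ cut out a subvariety of codimension $n$. For
such $e$ the algebra $\Zc_e$ is polynomial and $\Sr(\g^e)$ is free over it.
They show that $e$ is good exactly when the first assumption above holds,
and they verify this for several families of orthogonal Jordan types. They also
give a counterexample to the conjecture in $\so_{14}$. To our knowledge, in
types $B$ and $D$ there was no criterion for $\Zc_e$ to be polynomial, and it
was not known whether $\Zc_e$ is always finitely generated.

\paragraph{The orthogonal case.}

From now on $\g=\so_N$ with $N\ge3$, so that $n=\lfloor N/2\rfloor$. Let
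$\la=(\la_1\ge\dots\ge\la_r)$ be the Jordan type of $e$. Each even part of
$\la$ has even multiplicity. Put $s_k=\la_1+\dots+\la_k$ and introduce the set
\begin{equation}\label{I}
I=\{\,i\ |\ 2\le 2i\le r,\quad s_{2i-1}\ \text{is even},\quad \la_{2i}<\la_1\,\}.
\end{equation}

\begin{mthm}
Let $e$ be any nilpotent element of $\so_N$.
\begin{enumerate}
\item[$i)$] The algebra $\Zc_e$ is finitely generated.
\item[$ii)$] It is a polynomial algebra if and only if $I$ contains no two
consecutive integers. In all other cases its spectrum is singular.
\item[$iii)$] The $\Zc_e$-module $\Sr(\g^e)$ is free if and only if either
$I$ is empty, or all parts of $\la$ are even and $I$ has one element.
\end{enumerate}
\end{mthm}

Part $iii)$ classifies the good elements of $\so_N$. All three parts are
deduced from Theorem~\ref{thm:inv}, which identifies $\Zc_e$ with the
invariants of an explicit action of a vector group. The basic case of this
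action is
\begin{equation}\label{basic}
(P,Y)\mapsto(P,\,Y+PQ),
\end{equation}
where $P$, $Q$ and $Y$ are polynomials in one variable of degrees at most $c$,
$c$ and $2c$.

\begin{example}\label{ex:int}
For $\la=(3,3,2,2)$ we have $I=\{2\}$. The algebra $\Zc_e$ is freely generated
by elements of degrees $1,1,2,2,5$, but $\Sr(\g^e)$ is not free over it; see
Example~\ref{ex:gen}. For $\la=(3,3,2,2,2,2)$ we have $I=\{2,3\}$, and we
recover the counterexample of \cite{cm1}. The same set $I$ occurs for
$(3,3,2,2,2,2,1)$ in type $B_7$ and for $(4,4,2,2,2,2)$ in type $D_8$.
\qed
\end{example}

Our starting point is the argument by which Futorny and Molev \cite{fm} found
free generators of the shift of argument subalgebra of a singular matrix. The
vanishing of minors of a Jordan matrix makes some coefficients of the shifted
characteristic polynomial redundant. The number of remaining coefficients
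meets a lower bound coming from geometry, so they are independent. We apply
this scheme to arcs through $e$ instead of lines. The lower bound then comes
from a theorem of Ein, Musta\c{t}\u{a} and Yasuda on jet schemes
\cite{em,emy}, which replaces Bolsinov's criterion and yields flatness as
well. Jets of the nilpotent cone were applied to invariant theory in this way
by Eisenbud and Frenkel \cite{ef}.

In the orthogonal case there are extra relations, which say that certain
polynomials are squares. These relations are known. They appear in
Spaltenstein's work on the Kazhdan--Lusztig map \cite{s} and in the
description of the Hitchin base in type $D$ \cite{cd,bk,bddp}. The point of
the present paper is that the invariants lost through these relations reappear
one order higher in $t$, where they are governed by \eqref{basic}, and that
there are no other invariants. Finite generation is then derived from the
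theorem of Birkar, Cascini, Hacon and McKernan \cite{bchm}. This step gives
no explicit generators when $\Zc_e$ is not polynomial. We do not treat the
exceptional types.

\section{Coefficients of the characteristic polynomial}
\label{sec:coef}

Let $\g=\so(V)$, where $V$ has a nondegenerate symmetric form $(\ ,\ )$. We
refer to \cite{j} for standard facts on nilpotent orbits. Choose a Jordan basis
$e^av_i$ of $V$, with $1\le i\le r$ and $0\le a<\la_i$, such that the matrix
$J_{ij}=(v_i,e^{\la_j-1}v_j)$ is block-diagonal, with a block $(1)$ for each odd
part and a block
$\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ for each pair of
equal even parts.

Set $\la_0=\infty$ and $\la_{r+1}=0$. An integer $i$ with $0\le 2i\le r$ is a
{\em cut} if $\la_{2i}>\la_{2i+1}$. Breaking $\la$ after row $2i$ for each cut
$i$, we divide it into {\em segments}. In each segment the even parts have even
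multiplicity, and $s_{2i}$ is even for every cut $i$. A segment
$\nu=(\nu_1,\dots,\nu_h)$ is called {\em even} or {\em odd} according to the
parity of $\nu_1$. The definitions give the following description.
\begin{itemize}
\item An even segment consists of an even number of equal parts.
\item In an odd segment $\nu_{2i}=\nu_{2i+1}$ whenever $2\le 2i<h$. If $h$ is even,
then $\nu_h$ is odd. If $h$ is odd, then the segment is the last one.
\end{itemize}
Let $I_0$ be the set of those $i$ for which the rows $2i-1$ and $2i$ lie in an
even segment. For $2i-1\le r$ this is equivalent to $s_{2i-1}$ being even. Thus
$I$ is obtained from $I_0$ by deleting the indices which come from the first
segment.

For $X\in\g$ write
\[
\det(u-X)=\sum_{j=0}^N\De_j(X)\,u^{N-j}.
\]
The basic invariants of $\g$ are the $\De_j$ with $j$ even and $0<j<N$,
together with the Pfaffian if $N$ is even. We normalize the latter by
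$\Pf^{\,2}=\De_N$. Put $m=r+1$ and
\[
X(t)=e+t\,x_1+\dots+t^m x_m,\qquad (x_1,\dots,x_m)\in\g^m.
\]
For $l\le m$ denote by $\De_j^{(l)}$ and $\Pf^{(l)}$ the coefficients of $t^l$
in $\De_j(X(t))$ and $\Pf(X(t))$. They are homogeneous of degree $l$ for the
grading of $\CC[\g^m]$ in which the coordinates of $x_i$ have degree $i$.

For $1\le j\le N$ let $\rho(j)$ be the number $k$ such that $s_{k-1}<j\le s_k$.
Let $C_{ij}$ be the coefficient of $v_i$ in $x_1e^{\la_j-1}v_j$. For
$K\subset\{1,\dots,r\}$ we write $C_K$ for the corresponding principal
submatrix of $C=(C_{ij})$, and we put $[k]=\{1,\dots,k\}$. The first assertion
of the next lemma is the vanishing property of \cite[Sec.~4]{fm}.

\begin{lem}\label{lem:van}
We have $\De_j^{(l)}=0$ for $l<\rho(j)$. Moreover,
\[
\De_{s_k}^{(k)}=(-1)^k\sum_K\det C_K,
\]
summed over the $k$-element sets $K$ with $\sum_{i\in K}\la_i=s_k$.
\end{lem}

\begin{proof}
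Up to sign, $\De_j$ is the sum of the principal minors of size $j$. Suppose
that the index set of such a minor meets $c$ Jordan blocks. Then
$c\ge\rho(j)$, and the submatrix contains at most $j-c$ nonzero entries of $e$.
So each term of the minor of $X(t)$ has at least $c$ factors from $X(t)-e$.

If $j=s_k$ and there are exactly $k$ such factors, then the index set is a union
of $k$ blocks and all nonzero entries of $e$ in these blocks are used. The other
factors then contribute entries of $C$. Hence we may assume that all other
entries of $x_1$ vanish, in which case
$\det(u-e-tx_1)=\det\big(\diag(u^{\la_1},\dots,u^{\la_r})-tC\big)$.
Expanding this determinant gives the formula.
\end{proof}

The matrix $A=J^TC$ has the entries $(e^{\la_i-1}v_i,\,x_1e^{\la_j-1}v_j)$, so
it is skew-symmetric. For a cut $i$ put $p_i=\Pf A_{[2i]}$; in particular,
$p_0=1$. Now let $S$ be an even segment occupying the rows $2a+1,\dots,2b$, and
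let $E$ be the diagonal matrix with $2a$ zeros followed by $2b-2a$ ones. Then
$J_{[2b]}E$ is skew-symmetric, and we define $p_a,\dots,p_b$ by
\[
\Pf\big(zA_{[2b]}+J_{[2b]}E\big)=z^aP_S(z),\qquad
P_S(z)=\sum_{i=a}^b p_i\,z^{i-a}.
\]
For the cuts $a$ and $b$ this agrees with the previous definition. Each $p_i$ is
a homogeneous polynomial of degree $i$ in $x_1$.

\begin{cor}\label{cor:sq}
For every cut $i$ and every even segment $S$ as above we have
\begin{equation}\label{sq}
\De^{(2i)}_{s_{2i}}=p_i^2\qquad\text{and}\qquad
\sum_{k=2a}^{2b}\De^{(k)}_{s_k}\,z^{k-2a}=P_S(z)^2.
\end{equation}
\end{cor}

\begin{proof}
For a cut $i$ the only set $K$ in Lemma~\ref{lem:van} is $[2i]$, and
$\det J_{[2i]}=1$. For $2a\le k\le 2b$ the sets $K$ are those with
$[2a]\subset K\subset[2b]$. Hence the sum in \eqref{sq}, multiplied by $z^{2a}$,
equals $\det(E-zC_{[2b]})$. Multiplying this matrix on the left by
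$-J_{[2b]}^T$ gives $zA_{[2b]}+J_{[2b]}E$ and does not change the determinant.
\end{proof}

If $N$ is even, then $r/2$ is a cut. Therefore $\Pf^{(l)}=0$ for $l<r/2$, and we
fix the sign of the Pfaffian so that $\Pf^{(r/2)}=p_{r/2}$.

Starting with the $mn$ coefficients of $t,\dots,t^m$ in the basic invariants of
$X(t)$, form a family $\Fc$ by the following steps:
\begin{enumerate}
\item delete $\De_j^{(l)}$ for $l<\rho(j)$, and $\Pf^{(l)}$ for $l<r/2$;
\item delete $\De^{(2i-1)}_{s_{2i-1}}$ for $i\in I_0$;
\item replace $\De^{(2i)}_{s_{2i}}$ by $p_i$ whenever $0<2i<r$ and $i$ is a cut
or belongs to $I_0$.
\end{enumerate}
Let $\Bc$ be the subalgebra of $\CC[\g^m]$ generated by $\Fc$. By
Corollary~\ref{cor:sq} it contains all of the original coefficients. Put
$d=(\dim\g^e-n)/2$.

\begin{lem}\label{lem:count}
The family $\Fc$ has $mn-d$ members.
\end{lem}

\begin{proof}
Let $\sigma=\sum_{j=1}^N(\rho(j)-1)=\sum_k(k-1)\la_k$, and let $\sigma_0$ be the
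part of the first sum taken over even $j$. If $\la$ has $o$ odd parts, then
$\dim\g^e=\sigma+(N-o)/2$, so that $2d=\sigma-\lfloor o/2\rfloor$.

Let $\epsilon$ be the number of $k\in\{1,\dots,r\}$ with $s_k$ even. Counting
separately those with $\la_k$ odd and those with $\la_k$ even, we get
$\epsilon=\lfloor o/2\rfloor+2|I_0|$. The difference $\rho(j+1)-\rho(j)$ is $1$
if $j$ is one of the $s_k$, and $0$ otherwise. Hence
$\sigma-2\sigma_0=\epsilon$ for odd $N$, and $2\sigma_0-\sigma=r-\epsilon$ for
even $N$. The first step deletes $\sigma_0$ coefficients for odd $N$, and
$\sigma_0-r/2$ coefficients for even $N$. In both cases this number is
$(\sigma-\epsilon)/2=d-|I_0|$. The second step deletes $|I_0|$ more.
\end{proof}

We will use the following result, which combines inversion of adjunction
\cite{em} with the description of minimal log discrepancies by jets \cite{emy}.
Let $Z$ be a normal variety which is locally a complete intersection, and let
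$W\subsetneq Z$ be closed. Then the $m$-jets of $Z$ with origin in $W$ form a
set of dimension at most
\begin{equation}\label{jets}
(m+1)\dim Z-\mld(W;Z).
\end{equation}
Here $\mld(W;Z)$ is the infimum of $1+\ord_D K_{\wt Z/Z}$ over all resolutions
$\wt Z\to Z$ and all prime divisors $D\subset\wt Z$ which map into $W$.

\begin{prop}\label{prop:free}
The family $\Fc$ is algebraically independent, and $\CC[\g^m]$ is a free
$\Bc$-module.
\end{prop}

\begin{proof}
The nilpotent cone $\Nc$ is a normal complete intersection defined by the basic
invariants. If all members of $\Fc$ vanish at a point, then $X(t)$ is an $m$-jet
of $\Nc$ with origin $e$. We claim that such jets form a set of dimension at
most $m\dim\Nc+d$.

If $e$ is regular, then it is a smooth point of $\Nc$ and the claim is clear.
Otherwise let $W$ be the closure of the orbit of $e$, so that
$\dim W=\dim\Nc-2d$. The Springer resolution is crepant, and the preimage of $W$
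has codimension $d$ by the formula for the dimension of Springer fibers. Hence
$\mld(W;\Nc)=d$. The sets of jets at different points of the orbit are
isomorphic, so the claim follows by subtracting $\dim W$ from \eqref{jets}.

Thus the zero set of $\Fc$ has codimension at least $mn-d$ in $\g^m$. By
Lemma~\ref{lem:count}, $\Fc$ is a regular sequence of homogeneous polynomials of
positive degrees, and both assertions follow.
\end{proof}

\section{Invariants of $\g^e$}
\label{sec:inv}

We first show that $\Bc$ is algebraically closed in $\CC[\g^m]$. This is a local
counterpart of the connectedness of generic fibers of parabolic Hitchin maps;
cf.\ \cite{www}. We prove it by constructing an arc with a prescribed
characteristic polynomial, one segment at a time.

Let $\Bbbk\supset\CC$ be a field and put $\Oc=\Bbbk[[t]]$. For a matrix $L$ over
$\Oc[u]$ set $L^*=L(-u)^T$. The words {\em even} and {\em odd}, applied to
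polynomials, refer to the variable $u$. For a partition
$\nu=(\nu_1,\dots,\nu_h)$ let $\ai_\nu$ be the ideal of $\Oc[u]$ generated by the
monomials $t^ku^{\nu_{k+1}+\dots+\nu_h}$ with $k=1,\dots,h$.

\begin{lem}\label{lem:mat}
Let $\nu=(\nu_1,\dots,\nu_h)$ be a segment, and let
$\chi\in u^{|\nu|}+\ai_\nu$ satisfy $\chi^*=(-1)^{|\nu|}\chi$. If $h$ is even,
suppose that $t^{-h}\chi(0)$ is the square of a unit of $\Oc$. If $\nu$ is even,
give $t$ the weight $\nu_1$ and $u$ the weight $1$, and suppose also that the
component of $\chi$ of lowest weight is a square in $\Bbbk[t,u]$.

Then there is an $h\times h$ matrix $L$ over $\Oc[u]$ with $L^*=-L$ and
$\det L=\chi$, whose reduction modulo $t$ is a direct sum of blocks
\[
(\pm u^{\mu})\qquad\text{and}\qquad
\begin{pmatrix}0&\pm u^{\mu}\\ u^{\mu}&0\end{pmatrix}
\]
corresponding to single parts $\mu$ and to pairs of equal parts $\mu$ of $\nu$.
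\end{lem}

\begin{proof}
Write $h=2c+1$ or $h=2c+2$, and put $\mu_i=\nu_{2i}=\nu_{2i+1}$ for
$i=1,\dots,c$. Let $D$ be the matrix with rows $1,\dots,c$ and columns
$0,\dots,c$ whose nonzero entries are $D_{i,i-1}=-t$ and $D_{ii}=u^{\mu_i}$. Its
signed maximal minors form the column $\xi$ with the entries
$\xi_i=t^iu^{\mu_{i+1}+\dots+\mu_c}$, and $D\xi=0$. For any square matrix $M$ of
size $c+1$ we have
\begin{equation}\label{det}
\det\begin{pmatrix}M&-D^*\\ D&0\end{pmatrix}=\xi^*M\xi,
\end{equation}
as one sees by replacing the basis vector with index $0$ by $\xi/\xi_0$.

Let $\bi$ be the ideal generated by the products $t\,\xi_i\xi_j$. Every odd
element of $\bi$ equals $\xi^*M\xi$ for some $M$ divisible by $t$ with $M^*=-M$.
Indeed, since $\xi_i^*=\pm\xi_i$, it equals $\xi^*M'\xi$ for some $M'$ divisible
by $t$, and we take $M=(M'-M'^*)/2$.

Suppose first that $h=2c+1$. The generators of $\ai_\nu$ are $t\xi_i^2$ and
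$t\xi_{i-1}\xi_i$, so that $\chi-u^{|\nu|}=\xi^*M\xi$ with $M$ as above. After
adding $\pm u^{\nu_1}$ to $M_{00}$, the matrix in \eqref{det} has the required
properties.

Next let $\nu$ be odd and $h=2c+2$. Put $\nu'=(\nu_1,\dots,\nu_{h-1})$, so that
$\ai_\nu=u^{\nu_h}\ai_{\nu'}+(t^h)$. By the assumption on $\chi(0)$, there is an
even polynomial $g$ with $\chi\equiv t^hg^2$ modulo $u^{\nu_h}$. The polynomial
$\chi'=u^{-\nu_h}(\chi-t^hg^2)$ is odd and lies in $u^{|\nu'|}+\ai_{\nu'}$. Take
the matrix constructed above for $\chi'$ and add one row and one column. Put
$u^{\nu_h}$ on the diagonal, $tg$ in the new row under the column $c$ of $M$,
$-tg$ in the transposed position, and zeros elsewhere. Taking the Schur
complement adds $t^2g^2u^{-\nu_h}$ to $M_{cc}$. By \eqref{det}, the determinant
is $u^{\nu_h}\chi'+t^hg^2=\chi$.

Finally, let $\nu$ be even, with $h=2c+2$ parts equal to $\mu$. A monomial
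$t^\alpha u^\beta$ lies in $tu\,\bi$ provided that $\alpha\ge2$, $\beta\ge1$ and
its weight exceeds $h\mu$. Write the component of $\chi$ of lowest weight as
$\phi_0^2$, where $\phi_0=u^{(c+1)\mu}+\dots+\pi\,t^{c+1}$ and $\pi\ne0$. The
difference $\chi-\phi_0^2$ is divisible by $t$, and its coefficient of $t$ has
the form $2u^{(2c+1)\mu}g(u)$ with $g$ even and $g(0)=0$. Put
\[
\phi=\phi_0+t\,u^{c\mu}g(u)+t^{c+2}\theta,
\]
where $\theta\in\Oc$ is chosen so that $\phi(0)^2=\chi(0)$. Then $\phi$ is even,
and $\chi-\phi^2$ is divisible by $t^2u$ and has only terms of weight greater
than $h\mu$. So $\chi-\phi^2=tu\,\xi^*M\xi$ with $M$ as above. Choose a row
$\gamma$ with $\gamma\xi=\phi$ and $\gamma\equiv(u^\mu,0,\dots,0)$ modulo $t$, and
set
\[
L=\begin{pmatrix}M&-D^*&-\gamma^*\\ D&0&0\\ \gamma&0&tu\end{pmatrix}.
\]
The cofactor of the entry $tu$ is $\xi^*M\xi$. If this entry is replaced by zero,
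the determinant becomes $\phi\phi^*=\phi^2$. Hence $\det L=\chi$.
\end{proof}

\begin{prop}\label{prop:closed}
Every element of $\CC[\g^m]$ which is algebraic over $\Bc$ belongs to $\Bc$.
\end{prop}

\begin{proof}
Let $\Bbbk$ be the field of fractions of $\Bc$. Define
$\chi=\sum_j\delta_j\,u^{N-j}\in\Oc[u]$ by $\delta_j=\sum_{l\le m}\De_j^{(l)}t^l$,
except that $\delta_N=\big(\sum_{l\le m}\Pf^{(l)}t^l\big)^2$ for even $N$. We
will find an element of $e+t\,\g\otimes\Oc$ with the characteristic polynomial
$\chi$.

By Lemma~\ref{lem:van}, the points $(j,\ord_t\delta_j)$ lie on or above the
convex polygon through the points $(s_k,k)$. For a cut $i$ the point
$(s_{2i},2i)$ is a corner or an endpoint of this polygon, and $\delta_{s_{2i}}$
has the lowest term $p_i^2t^{2i}\ne0$. So this point is also a vertex of the
Newton polygon of $\chi$. Grouping the roots by their valuations, we obtain a
factorization $\chi=\prod_S\chi_S$ over $\Oc$ into monic polynomials of degrees
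$|S|$, one for each segment $S$.

These factors satisfy the assumptions of Lemma~\ref{lem:mat}. Indeed, the Newton
polygon of $\chi_S$ is the corresponding piece of that of $\chi$, which gives
$\chi_S\in u^{|S|}+\ai_S$. The roots of $\chi_S$ are stable under the change of
sign. If $S$ lies between the cuts $a$ and $b$, then $\chi_S(0)$ has the lowest
term $(p_b/p_a)^2t^{2b-2a}$. If $S$ is even with parts $\mu$, then the other
factors have no roots of valuation $1/\mu$, so their components of lowest weight
are monomials. By \eqref{sq}, the component of lowest weight of $\chi_S$ is
therefore the square of $\sum_{i=a}^b(p_i/p_a)\,t^{i-a}u^{(b-i)\mu}$.

Let $L$ be the direct sum of the matrices given by the lemma, and put
$\Lambda=\Oc[u]^r/L\,\Oc[u]^r$. This module is killed by the monic polynomial
$\chi$. It has no $t$-torsion because $\det L\ne0$ modulo $t$. Hence it is free
of finite rank over $\Oc$, and comparing Fitting ideals shows that $u$ acts on
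it with the characteristic polynomial $\chi$. For $f,g\in\Oc[u]^r$ let $(f,g)$ be
the coefficient of $u^{-1}$ in $f^*L^{-1}g\in\Oc((u^{-1}))$. Since $L^*=-L$, this
defines a symmetric form on $\Lambda$ for which $u$ is skew-adjoint.

Modulo $t$, the form and the operator $u$ are defined over $\CC$, the form is
nondegenerate, and $u$ has Jordan type $\la$. So there is an isometry
$\Lambda/t\Lambda\cong V\otimes\Bbbk$ taking $u$ to $e$. As $\Oc$ is complete, it
lifts to an isometry $\Lambda\cong V\otimes\Oc$, and $u$ becomes the required
element of $e+t\,\g\otimes\Oc$.

Its coefficients of $t,\dots,t^m$ define a homomorphism
$\eta:\CC[\g^m]\to\Bbbk$. By the choice of $\chi$ and by \eqref{sq}, we have
$\eta(F)=\pm F$ for all $F\in\Fc$. These sign changes define an automorphism of
$\Bbbk$ by Proposition~\ref{prop:free}, so we may assume that $\eta$ is the
identity on $\Bc$. If $F\in\CC[\g^m]$ is algebraic over $\Bc$, then $\eta$ gives
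a $\Bbbk$-homomorphism from the field $\Bbbk[F]$ to $\Bbbk$. Hence $F\in\Bbbk$.
Finally, $\Bbbk\cap\CC[\g^m]=\Bc$ because $\CC[\g^m]$ is free over $\Bc$.
\end{proof}

Call a member of $\Fc$ {\em leading} if it is one of the $p_i$ or has the form
$\De_j^{(\rho(j))}$. There are $n-|I_0|$ leading members. For an even segment $S$
in the rows $2a+1,\dots,2b$ put
\[
y_k=\De^{(k+1)}_{s_k}\quad(2a\le k\le2b),\qquad
Y_S(z)=\sum_{k=2a}^{2b}y_k\,z^{k-2a}.
\]
The elements $y_k$ with $0<k<r$ belong to $\Fc$, while $y_0=0$. If the last segment
is even, then $y_r=2p_{r/2}\,w$, where $w=\Pf^{(r/2+1)}\in\Fc$. Let $\Cc$ be the
polynomial subalgebra of $\Bc$ generated by the leading members, by these $y_k$,
and by $w$ if the last segment is even.

Let $U$ be the vector group with the coordinates $q_i$, where $i\ge1$ and at
least one of $i$ and $i+1$ belongs to $I_0$. Put $q_0=0$ and
$Q_S(z)=\sum_{i=a}^bq_i\,z^{i-a}$. Define an action of $U$ on $\Cc$ which fixes the
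leading members and is given on the other generators by
\begin{equation}\label{act}
Y_S\mapsto Y_S+P_S\,Q_S,\qquad w\mapsto w+\tfrac12\,q_{r/2}.
\end{equation}
These formulas are consistent: at a cut $i$ each of them gives
$y_{2i}\mapsto y_{2i}+p_iq_i$. We regard $\Sr(\g^e)$ as the subalgebra of
$\CC[\g^m]$ which consists of the functions of $x_1$ modulo $[\g,e]$.

\begin{thm}\label{thm:inv}
For every nilpotent element $e\in\so_N$ we have $\Zc_e=\Cc^U$. This algebra has
transcendence degree $n$.
\end{thm}

\begin{proof}
Let $\De_{j,l}(x)$ be the homogeneous component of degree $l$ of $\De_j(e+x)$. It
vanishes for $l<\rho(j)$ by Lemma~\ref{lem:van}. So for $k=\rho(j)$ we have
\[
\De_j^{(k)}=\De_{j,k}(x_1),\qquad
\De_j^{(k+1)}=\De_{j,k+1}(x_1)+\partial_{x_2}\De_{j,k}(x_1),
\]
and similarly for the Pfaffian. Thus the generators of $\Cc$ depend only on
$x_1$ and $x_2$. Differentiating \eqref{sq}, we see that their values at
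$(x_1,x_2)$ are obtained from their values at $(x_1,0)$ by the transformation
\eqref{act} with $q_i=2\,\partial_{x_2}p_i(x_1)$. Hence the elements of $\Cc^U$
depend only on $x_1$.

The coefficients of the basic invariants of $X(t)$ are preserved when $X(t)$ is
conjugated, modulo $t^{m+1}$, by $\exp(tx)$ with $x\in\g$ or by $\exp(x)$ with
$x\in\g^e$. These coefficients determine the $p_i$ up to sign, so the $p_i$ are
preserved too, by continuity in $x$. The first conjugation replaces $x_1$ by
$x_1+[x,e]$. This proves that $\Cc^U\subset\Zc_e$.

A maximal string $\{a+1,\dots,b\}$ of consecutive elements of $I_0$ contributes
$2(b-a)+1$ non-leading generators to $\Cc$ and $b-a+1$ coordinates to $U$, with
both numbers reduced by one if $a=0$. The action is free where all $p_i$ are
nonzero. Since $U$ is unipotent, every rational invariant is a ratio of
polynomial invariants. So the transcendence degree of $\Cc^U$ is
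$(n-|I_0|)+|I_0|=n$.

By \eqref{index}, any $F\in\Zc_e$ is therefore algebraic over $\Cc^U$.
Proposition~\ref{prop:closed} gives $F\in\Bc$. Then $F\in\Cc$, because $\Cc$ is
generated by some of the free generators of $\Bc$. The $U$-orbit of $F$ is
finite and $U$ is connected, so $F\in\Cc^U$.
\end{proof}

\begin{example}\label{ex:gen}
For $\la=(3,3,2,2)$ the leading members are $\De_2^{(1)}$, $\De_4^{(2)}$, $p_1$ and
$p_2$. The action is
\[
y_2\mapsto y_2+p_1q_1,\qquad y_3\mapsto y_3+p_1q_2+p_2q_1,\qquad
w\mapsto w+\tfrac12\,q_2.
\]
The fifth generator of $\Zc_e$ is $p_1y_3-p_2y_2-2p_1^2w$, which has degree $5$.
\qed
\end{example}

\section{Proof of the Main Theorem}
\label{sec:proof}

We begin by removing the part of $U$ which acts by translations. Write
$U=U'\times U''$, where $U'$ has the coordinates $q_i$ with $i\in I_0\setminus I$,
together with $q_{r/2}$ if $r/2\in I$, and $U''$ has the remaining coordinates.
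Let $\Sigma\subset\Spec\Cc$ be given by $y_i=0$ for $i\in I_0\setminus I$, together
with $w=0$ if $r/2\in I$. Since $p_0=1$, for $i\in I_0\setminus I$ the action adds to
$y_i$ the coordinate $q_i$ and a combination of $q_1,\dots,q_{i-1}$. Hence the action
map $U'\times\Sigma\to\Spec\Cc$ is an isomorphism. The subspace $\Sigma$ is stable
under $U''$, so that $\Cc^U\cong\CC[\Sigma]^{U''}$.

A {\em run} is a maximal string $\{a+1,\dots,b\}$ of consecutive elements of $I$,
and its {\em length} is $b-a$. Here $a\ge1$, and the rows $2a+1,\dots,2b$ form a
union of even segments. Call the end $a$ {\em fixed} if $a\in I_0$, and the end
$b$ {\em fixed} if $2b=r$. Attach to the run the variables
\[
p_a,\dots,p_b,\qquad y_{2a},\dots,y_{2b},\qquad q_a,\dots,q_b,
\]
with $y_{2i}$ and $q_i$ set to zero if $i$ is a fixed end. Let $R$ be the algebra
of polynomials in these $p_i$ and $y_k$ which are invariant under the
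transformations $Y_S\mapsto Y_S+P_SQ_S$, where $S$ ranges over the segments of the
run. We also write these transformations as $y\mapsto y+\Phi(p)\,q$. Different
runs involve disjoint sets of variables. So Theorem~\ref{thm:inv} gives
\begin{equation}\label{tens}
\Zc_e\cong T\otimes\bigotimes_{\text{runs}}R,
\end{equation}
where $T$ is a polynomial algebra.

For a run with one segment, the finite generation of $R$ is essentially
Benoist's result on pairs of binary forms \cite{b}. For general runs we use the
following criterion, an instance of the familiar passage from log canonical rings
to Cox rings in \cite{bchm}.

\begin{lem}\label{lem:crit}
Let $\Xc$ be a smooth irreducible variety with a nowhere vanishing regular form
$\omega$ of top degree. Let $f\ne0$ be a regular function with reduced divisor
such that $\Xc_f=\{f\ne0\}$ is affine. Suppose that $\omega/f$ has at most simple
poles on every smooth variety birational to $\Xc$. Then the algebra $\CC[\Xc]$ of
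regular functions is finitely generated.
\end{lem}

\begin{proof}
The algebra $\CC[\Xc][f^{-1}]=\CC[\Xc_f]$ is finitely generated. Choose a normal
finitely generated subalgebra of $\CC[\Xc]$ which contains $f$ and has the same
localization, and let $Z$ be its spectrum. The components of the divisor of $f$
on $\Xc$ define divisorial valuations with centers on $Z$. Take a projective
resolution $\wt Z\to Z$, which is an isomorphism over $Z_f=\Xc_f$, such that the
zero set of $f$ is a simple normal crossing divisor $\bigcup_jD_j$ and these
valuations are given by $D_1,\dots,D_l$. Then $\CC[\Xc]$ is the algebra of regular
functions on $\wt Z\setminus\bigcup_{j>l}D_j$.

On $\wt Z$ write $\dv(\omega/f)=\sum(a_j-1)D_j$ and $\dv f=\sum b_jD_j$. We have
$a_j\ge0$ and $b_j\ge1$, with equalities for $j\le l$. Put
$\Theta=\frac12\sum_{j\le l}D_j+\frac34\sum_{j>l}D_j$. The pair $(\wt Z,\Theta)$ is
Kawamata log terminal, and $4(K_{\wt Z}+\Theta)$ is linearly equivalent to
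\[
H=4\dv(\omega/f)+2\dv f+4\Theta=\sum_{j>l}(4a_j+2b_j-1)\,D_j .
\]
All coefficients on the right are positive. By \cite[Theorem~1.2]{bchm}, the
relative log canonical algebra of a Kawamata log terminal pair with rational
boundary, projective over a quasi-projective base, is finitely generated if the log
canonical divisor is relatively big. Bigness is automatic for a birational
morphism. So $\bigoplus_{k\ge0}\Gamma(\wt Z,kH)$ is finitely generated over
$\CC[Z]$. The algebra $\CC[\Xc]=\bigcup_k\Gamma(\wt Z,kH)$ is its homomorphic image.
\end{proof}

In the next lemma $P$ and $Y$ range over the polynomials in $z$ of degrees at most
$c$ and $2c$, where $c\ge1$. Their resultant $\Res(P,Y)$ is taken with respect to
these formal degrees. Let $U_c$ be the space of polynomials $Q$ of degree at most $c$
with $Q(0)=0$.

\begin{lem}\label{lem:slice}
There is a morphism $\tau$ from the set $\{\Res(P,Y)\ne0\}$ to $U_c$ such that
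$\tau(P,Y+PQ)=\tau(P,Y)+Q$ for all $Q\in U_c$.
\end{lem}

\begin{proof}
Write $Y=y+z\wt Y$ with $y=Y(0)$. For $x\in\CC$ let $\tau_x$ be the product of $z$
and the Taylor polynomial of degree $c-1$ of $\wt Y/P$ at the point $x$. Then
$\tau_x$ has the required transformation property, and $P(x)^c\tau_x$ depends
polynomially on $(P,Y)$. It suffices to find $U_c$-invariant polynomials $g_x$ and
an integer $k$ such that
\begin{equation}\label{unity}
\sum_{x=0}^c g_x\,P(x)^c=\Res(P,Y)^k,
\end{equation}
for then we can take $\tau=\Res(P,Y)^{-k}\sum_x g_xP(x)^c\tau_x$.

Let $G$ be the resultant of $P$ and $\wt Y+H$, regarded as a polynomial in the
coefficients of an indeterminate polynomial $H$ of degree $2c-1$. Consider the
algebra generated by $y$, $\Res(P,Y)$ and the coefficients of $P$ and $G$. It
consists of $U_c$-invariants. By the Nullstellensatz, \eqref{unity} will follow if
each maximal ideal of this algebra which contains the coefficients of $P$ also
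contains $\Res(P,Y)$.

Choose a valuation $v$ of the algebraic closure of $\CC(P,Y)$ which is
nonnegative on the algebra and has such an ideal as its center. Factor
$P=\prod_{i=1}^c(\alpha_iz-\beta_i)$ and put
\[
\theta_i=\alpha_i^{2c-1}\,\wt Y(\beta_i/\alpha_i),\qquad
a_i=\min\{v(\alpha_i),v(\beta_i)\},\qquad
b_i=\min\{v(\theta_i),(2c-1)a_i\}.
\]
We have $G=\pm\prod_i\big(\theta_i+\alpha_i^{2c-1}H(\beta_i/\alpha_i)\big)$. Gauss's
lemma, applied to $P$ and to $G$, gives $\sum a_i>0$ and $\sum b_i\ge0$. Since
\[
\Res(P,Y)=\pm\prod_i\big(y\,\alpha_i^{2c}+\beta_i\theta_i\big),
\]
we get $v(\Res(P,Y))\ge\sum(a_i+b_i)>0$, as required.
\end{proof}

\begin{lem}\label{lem:fg}
The algebra $R$ of any run is finitely generated.
\end{lem}

\begin{proof}
The definition of $R$ depends only on the numbers of rows in the segments and on
which ends are fixed, and we prove the lemma for all such data. Suppose that the end
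$a$ is fixed. Attach a segment with two rows on the left, with its outer end not
fixed, and let $R'$ be the resulting algebra. Where $p_{a-1}\ne0$, the equations
$y_{2a-2}=y_{2a-1}=0$ define a slice for the action of $q_{a-1}$ and $q_a$, which is
stable under the other $q_i$. Hence $R'[p_{a-1}^{-1}]\cong R[y_{2a},p_{a-1}^{\pm1}]$,
and $R$ is finitely generated if $R'$ is. The same applies to the end $b$. So we may
assume that neither end is fixed.

The linear map $\Phi(p)$ is injective on the open set where all the polynomials
$P_S$ are nonzero, and the complement of this set has codimension at least two. Let
$\Xc$ be the total space of the vector bundle $\operatorname{coker}\Phi$ over this
set. Then $R=\CC[\Xc]$. The standard volume forms in the variables $p$, $y$ and $q$
induce a nowhere vanishing form $\omega$ of top degree on $\Xc$. We will apply
Lemma~\ref{lem:crit} to
\[
f=p_a\,p_b\prod_S\Res(P_S,Y_S).
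\]
The factors are distinct irreducible invariant polynomials, so the divisor of $f$ is
reduced.

On the affine variety of pairs $(p,y)$ with $f\ne0$ define polynomials $\tau_S$
from left to right. If the first segment has $2c$ rows, let $\tau_S$ be the Taylor
polynomial of degree $c$ of $Y_S/P_S$ at zero. For each later segment put
$\tau_S=\beta+\tau(P_S,Y_S-\beta P_S)$, where $\beta$ is the last coefficient of the
preceding polynomial and $\tau$ is given by Lemma~\ref{lem:slice}. The action takes
$\tau_S$ to $\tau_S+Q_S$. Hence $\Xc_f$ is isomorphic to the closed subvariety on
which all $\tau_S$ vanish, and so it is affine.

It remains to examine the poles of $\omega/f$. Consider a segment $S$ with
$P_S=\pi_0+\dots+\pi_cz^c$. Let $\zeta_1,\dots,\zeta_c$ be the roots of $P_S$, let
$\mathcal V$ be their Vandermonde determinant, and put $\eta_i=Y_S(\zeta_i)$. Then
$\Res(P_S,Y_S)=\pm\pi_c^{2c}\prod_i\eta_i$, and for fixed $\pi_0$ we have
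\[
d\pi_1\wedge\dots\wedge d\pi_c=\pm\,\pi_c^c\,\mathcal V\bigwedge_i\frac{d\zeta_i}{\zeta_i}.
\]
To compute the volume form on the fibers, filter the spaces of $y$ and $q$ from left
to right. The pair $(y_{2a},q_a)$ contributes the factor $p_a$. The segment $S$
contributes the volume form on the quotient of the space of polynomials $\wt Y$ of
degree less than $2c$ by the multiples of $P_S$, where $Y_S=Y_S(0)+z\wt Y$. By
Euclidean division, this is $\pm\pi_c^c$ times the standard form on the remainders.
Since $\prod_i\zeta_i=\pm\pi_0/\pi_c$, it equals
$\pm\pi_c^{c+1}(\pi_0\mathcal V)^{-1}\bigwedge_id\eta_i$. The total contribution of
$S$ is therefore
\[
\pm\frac{\pi_c}{\pi_0}\,\Res(P_S,Y_S)\bigwedge_i
\Big(\frac{d\zeta_i}{\zeta_i}\wedge\frac{d\eta_i}{\eta_i}\Big).
\]
The product of the ratios $\pi_c/\pi_0$ over all segments is $p_b/p_a$. Thus, over a
finite extension of the function field,
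\[
\frac{\omega}{f}=\pm\frac{dp_a}{p_a}\wedge\bigwedge_S\bigwedge_i
\Big(\frac{d\zeta_i}{\zeta_i}\wedge\frac{d\eta_i}{\eta_i}\Big).
\]
A product of logarithmic differentials has at most a simple pole along any divisor.
This property descends through a finite extension, because the order of a top
form plus one is multiplied by the ramification index. So Lemma~\ref{lem:crit}
applies.
\end{proof}

\begin{lem}\label{lem:pol}
If the run has length one, then $R$ is a polynomial algebra. Otherwise $\Spec R$ is
singular.
\end{lem}

\begin{proof}
Let the length be one, so that $b=a+1$. Define $F$ by the table
\[
\begin{array}{ll}
F=p_b^2\,y_{2a}-p_ap_b\,y_{2a+1}+p_a^2\,y_{2b}\qquad&\text{if no end is fixed},\\[0.2em]
F=p_a\,y_{2a+1}-p_b\,y_{2a}&\text{if only $b$ is fixed},\\[0.2em]
F=p_b\,y_{2a+1}-p_a\,y_{2b}&\text{if only $a$ is fixed},\\[0.2em]
F=y_{2a+1}&\text{if both ends are fixed}.
\end{array}
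\]
For $(p_a,p_b)\ne(0,0)$, the function $F$ is a nonzero linear form in $y$ whose kernel
is the image of $\Phi(p)$. So $R$ is the algebra of regular functions on
$(\CC^2\setminus\{0\})\times\CC$, that is, $R=\CC[p_a,p_b,F]$.

Now let the length be at least two, and suppose that $\Spec R$ is smooth. Grade $R$
by the degree in $y$. Then $R_0=\CC[p_a,\dots,p_b]$, and $R_1$ is the kernel of the
transposed map $\Phi^T$ of free $R_0$-modules. The conormal module of the smooth
subvariety $\Spec R_0\subset\Spec R$ is projective and has $R_1$ as a direct summand.
Hence $\Mc=\operatorname{coker}\Phi^T$ has projective dimension at most two. By the
Auslander--Buchsbaum formula, its associated primes have height at most two. We will
find one of larger height.

The support of $\Mc$ is the set where $\Phi(p)$ is not injective, so it lies in the
union of the subspaces $\{P_S=0\}$. None of these subspaces contains another.
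Suppose that some segment $S$ has $2c\ge4$ rows. Where $P_S=0$, the coordinate $q_i$
corresponding to an inner coefficient of $Q_S$ acts trivially. Hence $\{P_S=0\}$ is an
irreducible component of the support, and its codimension is $c+1\ge3$.

Otherwise all segments have two rows. Let $g_i\in\Mc$ be the generator dual to $q_i$,
with $g_i=0$ for a fixed end. These generators satisfy
\[
p_i\,g_i=0\qquad\text{and}\qquad p_{i-1}\,g_i+p_i\,g_{i-1}=0.
\]
Choose $i$ with $a<i<b$. Then $g_i$ is killed by $p_i$, $p_{i-1}^2$ and $p_{i+1}^2$.
At every point with $p_{i-1}=p_i=p_{i+1}=0$ the coordinate $q_i$ acts trivially, so
$g_i$ is nonzero in the fiber of $\Mc$. Thus the support of the submodule $R_0\,g_i$ is
exactly this subspace of codimension three. In both cases we have a contradiction.
\end{proof}

Parts $i)$ and $ii)$ of the Main Theorem follow from \eqref{tens} and
Lemmas~\ref{lem:fg} and~\ref{lem:pol}.

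The condition in part $iii)$ says that every run has length one and both ends fixed.
Equivalently, the group $U''$ is trivial. In this case $\Cc$ is a polynomial algebra
over $\Zc_e$, so that $\CC[\g^m]$ is free over $\Zc_e$ by
Proposition~\ref{prop:free}. Its graded direct summand $\Sr(\g^e)$ is then free as
well.

Conversely, suppose that $\Sr(\g^e)$ is free over $\Zc_e$. Regularity descends along
faithfully flat extensions, so all runs have length one. Suppose that one of them has
an end which is not fixed. The element $F$ of Lemma~\ref{lem:pol}, extended from
$\Sigma$ to a $U$-invariant, lies in the ideal of $\Cc$ generated by $p_a$ and $p_b$.
So the regular sequence $p_a,p_b,F$ of $\Zc_e$ is not regular in $\CC[\g^m]$. This is
impossible, since $\CC[\g^m]$ is a polynomial algebra over $\Sr(\g^e)$ and hence is
free over $\Zc_e$. The Main Theorem is proved.

\begin{cor}\label{cor:thirteen}
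Premet's conjecture holds for all nilpotent elements of $\so_N$ if and only if
$N\le13$.
\end{cor}

\begin{proof}
Two consecutive elements of $I$ give four even parts of $\la$. They are preceded by
the first segment, which has at least two parts, all of them larger. Hence
$N\ge3+3+4\cdot2=14$. For $N\ge14$ the partition $(3,3,2,2,2,2,1^{N-14})$ has
$I=\{2,3\}$.
\end{proof}

The results extend to centralizers of arbitrary elements.

\begin{cor}\label{cor:all}
Let $\mu$ be any element of a Lie algebra $\mathfrak{k}$ equal to $\gl_N$, $\spa_N$ or
$\so_N$. Then the center of $\Ur(\mathfrak{k}^\mu)$ is finitely generated. It fails to
be a polynomial algebra exactly when $\mathfrak{k}=\so_N$ and the set \eqref{I}, formed
from the Jordan blocks of $\mu$ with eigenvalue zero, contains two consecutive
integers.
\end{cor}

\begin{proof}
By the Jordan decomposition, $\mathfrak{k}^\mu$ is a direct sum of centralizers of
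nilpotent elements in general linear Lie algebras and in at most one symplectic or
orthogonal Lie algebra. The latter acts on the generalized kernel of $\mu$. The
algebra of symmetric invariants is the tensor product of those of the summands. Now
apply \cite{ppy} to the general linear and symplectic summands, the Main Theorem to
the orthogonal summand, and Duflo's isomorphism.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ap}
T. Arakawa and A. Premet,
{\it Quantizing Mishchenko--Fomenko subalgebras for centralizers via affine
$W$-algebras}, Trans. Moscow Math. Soc. {\bf 78} (2017), 217--234.

\bibitem{bddp}
A. Balasubramanian, J. Distler, R. Donagi and C. Perez-Pardavila,
{\it The Hitchin image in type-D}, preprint, 2023.

\bibitem{bk}
D. Baraglia and M. Kamgarpour,
{\it On the image of the parabolic Hitchin map},
Q. J. Math. {\bf 69} (2018), 681--708.

\bibitem{b}
O. Benoist,
{\it On the birational geometry of the parameter space for codimension $2$ complete
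intersections}, preprint, 2012.

\bibitem{bchm}
C. Birkar, P. Cascini, C. D. Hacon and J. McKernan,
{\it Existence of minimal models for varieties of log general type},
J. Amer. Math. Soc. {\bf 23} (2010), 405--468.

\bibitem{bb}
J. Brown and J. Brundan,
{\it Elementary invariants for centralizers of nilpotent matrices},
J. Aust. Math. Soc. {\bf 86} (2009), 1--15.

\bibitem{cd}
O. Chacaltana and J. Distler,
{\it Tinkertoys for the $D_N$ series},
J. High Energy Phys. (2013), no.~2, 110.

\bibitem{cm1}
J.-Y. Charbonnel and A. Moreau,
{\it The symmetric invariants of centralizers and Slodowy grading},
Math. Z. {\bf 282} (2016), 273--339.

\bibitem{cm2}
J.-Y. Charbonnel and A. Moreau,
{\it The symmetric invariants of centralizers and Slodowy grading II},
Algebr. Represent. Theory {\bf 20} (2017), 1341--1363.

\bibitem{d}
M. Duflo,
{\it Op\'erateurs diff\'erentiels bi-invariants sur un groupe de Lie},
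Ann. Sci. \'Ecole Norm. Sup. {\bf 10} (1977), 265--288.

\bibitem{em}
L. Ein and M. Musta\c{t}\u{a},
{\it Inversion of adjunction for local complete intersection varieties},
Amer. J. Math. {\bf 126} (2004), 1355--1365.

\bibitem{emy}
L. Ein, M. Musta\c{t}\u{a} and T. Yasuda,
{\it Jet schemes, log discrepancies and inversion of adjunction},
Invent. Math. {\bf 153} (2003), 519--535.

\bibitem{ef}
D. Eisenbud and E. Frenkel, appendix to: M. Musta\c{t}\u{a},
{\it Jet schemes of locally complete intersection canonical singularities},
Invent. Math. {\bf 145} (2001), 397--424.

\bibitem{fm}
V. Futorny and A. Molev,
{\it Quantization of the shift of argument subalgebras in type $A$},
Adv. Math. {\bf 285} (2015), 1358--1375.

\bibitem{j}
J. C. Jantzen,
{\it Nilpotent orbits in representation theory},
in: Lie Theory, Progr. Math. {\bf 228}, Birkh\"auser, Boston, 2004, 1--211.

\bibitem{my}
A. Molev and O. Yakimova,
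{\it Quantisation and nilpotent limits of Mishchenko--Fomenko subalgebras},
Represent. Theory {\bf 23} (2019), 350--378.

\bibitem{ppy}
D. Panyushev, A. Premet and O. Yakimova,
{\it On symmetric invariants of centralisers in reductive Lie algebras},
J. Algebra {\bf 313} (2007), 343--391.

\bibitem{s}
N. Spaltenstein,
{\it Polynomials over local fields, nilpotent orbits and conjugacy classes in Weyl
groups}, Ast\'erisque {\bf 168} (1988), 191--217.

\bibitem{www}
B. Wang, X. Wen and Y. Wen,
{\it On the generic fibers and true base of parabolic ${\rm SO}_{2n}$-Hitchin
systems}, preprint, 2025.

\bibitem{y:ic}
O. Yakimova,
{\it The index of centralizers of elements in classical Lie algebras},
Funct. Anal. Appl. {\bf 40} (2006), 42--51.

\bibitem{y:ce}
O. Yakimova,
{\it A counterexample to Premet's and Joseph's conjectures},
Bull. Lond. Math. Soc. {\bf 39} (2007), 749--754.

\end{thebibliography}

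\end{document}
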